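\documentclass{article}

\usepackage{amsmath,amssymb,amsthm}

\def\Enn{{\mathbb N}}
\def\Que{{\mathbb Q}}
\def\Zee{{\mathbb Z}}
\def\Eff{{\mathbb F}}
\def\Enni{{\Enn_{\infty}}}
\def\cA{{\mathcal A}}
\def\cR{{\mathcal R}}
\def\cU{{\mathcal U}}
\DeclareMathOperator{\ord}{ord}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{openproblem}[theorem]{Open Problem}

\begin{document}

\title{ALGEBRAIC INDEPENDENCE OF REGULAR SEQUENCES IN DIFFERENT NUMERATION SYSTEMS}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that regular sequences in abstract numeration systems with
multiplicatively independent growth rates are algebraically unrelated: over any
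field $K$, their generating series generate algebras that are linearly disjoint
over $K(x)$. No Pisot or primitivity hypothesis is needed. It follows that a
sequence regular in two such systems is ultimately quasi-polynomial, and that in
characteristic $0$ the generating series of aperiodic morphic words with pairwise
independent growth rates are algebraically independent. We also show how to decide
polynomial identities that mix counting functions from several Pisot numeration
systems. The proof is elementary, and uses no earlier form of Cobham's theorem.
\end{abstract}

\section{Introduction}

Let $(f(n))_{n \geq 0}$ be a sequence over a field $K$, with generating series
$F = \sum_{n \geq 0} f(n) x^n$. The sequence is {\it $k$-regular}
\cite{AS92} if there are vectors $u,v$ and a matrix-valued morphism $\mu$ such that
$f(n) = u \mu(w) v$, where $w$ is the base-$k$ representation of $n$. The
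$k$-regular sequences with finitely many values are the $k$-automatic sequences.

Charlier, Rampersad, and Shallit \cite{CRS} showed that counting problems about
automatic sequences have regular sequences as their answers, and they carried both
the notion and the result over to Pisot numeration systems. For example, the number
of length-$n$ factors of the Thue-Morse word is $2$-regular, and the number of
partitions of $n$ into distinct Fibonacci numbers is regular in the Fibonacci
system \cite{Berstel}. Each answer comes attached to a numeration system. Is the
system an artifact of the method, or is it intrinsic to the answer? Can answers
attached to different systems be related in any way?

Call real numbers $\alpha, \beta > 1$ {\it (multiplicatively) independent} if
$\log \alpha / \log \beta$ is irrational. The following results are known.

\begin{itemize}
\item[(a)] A sequence that is automatic in two independent bases is ultimately
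periodic (Cobham \cite{Cobham69}). After many partial results, Durand
\cite{Durand} extended this to morphic words.

\item[(b)] A sequence that is regular in two independent integer bases satisfies a
linear recurrence (Bell \cite{Bell}).

\item[(c)] In characteristic $0$, a series satisfying Mahler equations in two
independent integer bases is rational (Adamczewski and Bell \cite{AB}; another
proof is due to Sch\"afke and Singer \cite{SS}).

\item[(d)] In characteristic $0$, two irrational Mahler series in independent
integer bases are algebraically independent (Adamczewski, Dreyfus, Hardouin, and
Wibmer \cite{ADHW}). For series with algebraic coefficients, the same holds for any
number of pairwise independent bases (Adamczewski and Faverjon \cite{AF}).
\end{itemize}

The proofs of (d) use difference Galois theory and transcendental number theory,
respectively. The method of \cite{AF18,AF} also reaches certain morphic words, but
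it places conditions on the incidence matrices; for instance, no eigenvalue may be
a root of unity. For general numeration systems we know of no published analogue
even of (b).

In this paper we prove a single theorem that contains (a)--(d), and that holds for
all abstract numeration systems of exponential growth, for any number of them, and
over every field. It says that {\it every algebraic relation among generating
series from independent systems follows from relations that involve one system at a
time}. The only nontrivial tool in the proof is van der Waerden's theorem.

The theorem is stated in Section~\ref{statement} and proved in
Sections~\ref{selfsim}--\ref{proofsec}. Its consequences for regular sequences and
morphic words are in Section~\ref{cobham}, and those for enumeration and
decidability are in Section~\ref{enum}.

In what follows $K$ is an arbitrary field, $\Enn = \lbrace 0,1,2,\ldots \rbrace$,
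and $\Enni = \Enn \cup \lbrace \infty \rbrace$. The {\it degree} of a rational
function is the larger of the degrees of its numerator and denominator in lowest
terms. All tensor products of algebras are taken over $K(x)$.

\section{Numeration systems and a new independence result}
\label{statement}

An {\it abstract numeration system} $S$ is given by an infinite regular language
$L$ over a totally ordered alphabet $\Sigma$ \cite{LR}. We order words first by
length and then lexicographically, write $\prec$ for this order, and list $L$ as
$(0)_S \prec (1)_S \prec \cdots$. Let $N(m)$ be the number of words of $L$ of length
less than $m$. The {\it growth rate} of $S$ is $\alpha = \lim N(m)^{1/m}$. We first
recall a standard estimate.

\begin{lemma}
The growth rate $\alpha$ exists. If $\alpha > 1$, then
$N(m) = \Theta(m^a \alpha^m)$ for some $a \in \Enn$.
\label{growth}
\end{lemma}

\begin{proof}
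Take a trim deterministic automaton for $L$ with $q$ states, and let $\pi(j)$ be
the total number of paths of length $j$ in it. The Jordan form of the adjacency
matrix gives $\pi(j) = \Theta(j^a \alpha^j)$, where $\alpha \geq 1$ is the spectral
radius. Clearly $N(m) \leq \sum_{j<m} \pi(j)$. Extending each path to an accepting
one gives $\pi(j) \leq q^2 N(j+2q)$. Both claims follow.
\end{proof}

From now on, {\it system} means an abstract numeration system of growth rate greater
than $1$. Two systems are {\it independent} if their growth rates are. Base $k$ is a
system of growth rate $k$, and a Pisot numeration system is a system whose growth
rate is the underlying Pisot number \cite{BH}.

A sequence $f : \Enn \rightarrow K$ is {\it $(K,S)$-regular} if there is a
{\it linear representation} $(u,\mu,v)$ over $K$ with $f(n) = u\, \mu((n)_S)\, v$
for all $n$. This is the definition of \cite{CRS} for Pisot systems and of
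\cite{CCS} in general.

A series $F \in K[[x]]$ is {\it $k$-Mahler}, for an integer $k \geq 2$, if
\begin{equation}
B_0(x) F(x) + B_1(x) F(x^k) + \cdots + B_d(x) F(x^{k^d}) = 0
\label{mahler}
\end{equation}
for some $d \geq 1$ and some $B_j \in K[x]$ with $B_0 \not= 0$. We say that $F$
{\it has rate $\alpha$} if it is the generating series of a $(K,S)$-regular sequence
for some system $S$ of growth rate $\alpha$, or if $\alpha$ is an integer and $F$ is
$\alpha$-Mahler.

Here is our main result.

\begin{theorem}
Let $I$ be a finite set, partitioned into blocks $I_1, \ldots, I_r$. For $i \in I$
let $F_i \in K[[x]]$ have rate $\alpha_i$, and suppose that $\alpha_i$ and
$\alpha_j$ are independent whenever $i$ and $j$ lie in different blocks. Let $\cA_b$
be the $K(x)$-algebra generated by the $F_i$ with $i \in I_b$. Then the
multiplication map
$$ \cA_1 \otimes \cdots \otimes \cA_r \rightarrow K((x)) $$
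is injective.
\label{main}
\end{theorem}

Equivalently, the ideal of polynomial relations among the $F_i$ over $K(x)$ is
generated by relations that each involve a single block. In particular, the
transcendence degrees of the blocks add. We also note the following special case.

\begin{corollary}
Under the same hypotheses with $r = 2$, we have $\cA_1 \cap \cA_2 = K(x)$.
\label{meet}
\end{corollary}

\begin{proof}
If $G$ lies in both algebras, then $G \otimes 1 = 1 \otimes G$ by
Theorem~\ref{main}. So $1$ and $G$ are linearly dependent over $K(x)$.
\end{proof}

The plan of the proof is as follows. For every $m$, a series of rate $\alpha$ can be
rewritten in terms of a fixed number of sparse series, whose exponents depend on the
``level'' $m$ but whose coefficients do not (Section~\ref{selfsim}). We choose one
level for each $F_i$ so that all the scales match, while the exponents from different
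blocks behave like separate variables (Section~\ref{levels}). Series in separate
variables satisfy no unexpected relations. The heart of the proof is that no
relation of small degree appears when these variables are replaced by powers of $x$
(Section~\ref{generalized}).

\section{Self-similar series}
\label{selfsim}

We begin by isolating the only property of our series that the proof uses.

\begin{definition}
Let $\alpha > 1$. A series $F \in K[[x]]$ is {\it $\alpha$-self-similar} if there
are a function $\ell(m) = m^a \alpha^m$ with $a \in \Enn$, a countably infinite set
$Y$, integer sequences $(p_y(m))_{m \geq 1}$ for $y \in Y$, and constants
$w_{j,y} \in K$ for $1 \leq j \leq s$ and $y \in Y$, such that

\begin{itemize}
\item[(S1)] all the $p_y$ lie in one finitely generated additive group of linear
recurrence sequences, each of which is $O(\ell(m))$;

\item[(S2)] for each $J$, only finitely many $y$ satisfy $p_y(m) \leq J \ell(m)$ for
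some $m \geq 1$;

\item[(S3)] for each $m \geq 1$ there are $A_{j,m} \in K(x)$, of degree
$O(\ell(m))$, with
$$ F = \sum_{1 \leq j \leq s} A_{j,m} \sum_{y \in Y} w_{j,y}\, x^{p_y(m)} .$$
\end{itemize}
\end{definition}

The next lemma is a weighted form of an observation of Cobham \cite{Cobham68}, who
related morphic words to functional equations in several variables.

\begin{lemma}
A series of rate $\alpha$ is $\alpha$-self-similar.
\label{isselfsim}
\end{lemma}

\begin{proof}
First let $f(n) = u\, \mu((n)_S)\, v$, where $S$ has growth rate $\alpha$, and take
$\ell(m) = m^a \alpha^m$ from Lemma~\ref{growth}. Take a complete deterministic
automaton for $L$ in which all states are accessible. Let $Q$ be its set of states,
and let $q(y)$ be the state reached on input $y$. Let $L_{q,m}$ be the set of words
of length $m$ accepted from $q$, and put $N_q(m) = |L_{q,m}|$. The sequences $N$ and
$N_q$ satisfy linear recurrences, and $N_q(m) \leq N(m+|Q|) = O(\ell(m))$.

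For $y \in \Sigma^*$ put
$$ p_y(m) = N(m) + \sum_{y' \prec y} N_{q(y')}(m) ,$$
where $y'$ ranges over $\Sigma^*$. These sequences satisfy (S1). The terms with
$|y'| < |y|$ show that $p_y(m) \geq N(m+|y|)$. So there is $c > 0$ such that
$p_y(m) \geq c\, \alpha^{|y|} \ell(m)$ for all $m \geq 1$ and all sufficiently long
$y$. This gives (S2).

A word of $L$ of length at least $m$ is uniquely of the form $yz$ with
$z \in L_{q(y),m}$. It represents the integer $p_y(m) + \rho_{q(y)}(z)$, where
$\rho_q(z)$ is the number of words of $L_{q,m}$ that precede $z$. Hence
$$ F = \sum_{n < N(m)} f(n) x^n + \sum_{q \in Q}
\Bigl( \sum_{y :\, q(y) = q} u \mu(y)\, x^{p_y(m)} \Bigr)
\Bigl( \sum_{z \in L_{q,m}} \mu(z) v\, x^{\rho_q(z)} \Bigr) .$$
The first sum, and the entries of the column vectors on the right, are polynomials
of degree $O(\ell(m))$. Expanding the products coordinate by coordinate gives (S3).
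Here $Y$ is $\Sigma^*$ together with one extra index, whose sequence $p_y$ is zero,
to account for the first sum.

Now let $F$ satisfy (\ref{mahler}), and let ${\bf F}(x)$ be the column vector with
entries $F(x^{k^j})$ for $0 \leq j < d$. Then $B_0(x) {\bf F}(x) = B(x) {\bf F}(x^k)$
for some polynomial matrix $B$, and so
$$ {\bf F}(x) = \frac{B(x) B(x^k) \cdots B(x^{k^{m-1}})}
{B_0(x) B_0(x^k) \cdots B_0(x^{k^{m-1}})}\ {\bf F}(x^{k^m}) .$$
The entries of this matrix have degree $O(k^m)$. So we can take $\ell(m) = k^m$,
$Y = \Enn$, and $p_y(m) = y k^m$.
\end{proof}

In Sections~\ref{levels}--\ref{proofsec} we prove Theorem~\ref{main} assuming only
that each $F_i$ is $\alpha_i$-self-similar. We fix the series and the blocks, and
write $\ell_i(m) = m^{a_i} \alpha_i^m$ and $p_{i,y}$ for the data attached to $F_i$.

\section{Choosing the levels}
\label{levels}

For integers $t$ beyond a fixed threshold, put
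$$ g_i(t) = \frac{t - a_i \log t}{\log \alpha_i}, \qquad
m_i(t) = \lfloor g_i(t) \rfloor \geq 1 .$$
Then
\begin{equation}
\ell_i(m_i(t)) = \Theta(e^t) \quad \text{for all $i \in I$}.
\label{scale}
\end{equation}
Matching scales in this way is familiar from Mahler's method \cite{AF}, where a
partition-regular notion of largeness is also used, and from Krebs's proof of
Cobham's theorem \cite{Krebs}.

Call $t_0, \ldots, t_M$ an {\it $M$-progression} if there are positive integers
$d_i$ such that
$$ m_i(t_h) = m_i(t_0) + h d_i \qquad \text{and} \qquad
\left| \frac{d_i}{d_j} - \frac{\log \alpha_j}{\log \alpha_i} \right|
\leq \frac{1}{M} $$
for all $i,j \in I$ and $0 \leq h \leq M$. Call a set of integers {\it large} if it
contains an $M$-progression for every $M \geq 1$.

\begin{lemma}
There is an ultrafilter $\cU$ on $\Enn$ all of whose members are large.
\label{ultra}
\end{lemma}

\begin{proof}
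We first show that $\Enn$ is large. Fix $M$ and $M'$, and color $t$ by the tuple
$(\lfloor 4 (g_i(t) - m_i(t)) \rfloor)_{i \in I}$. By van der Waerden's theorem there
is a length such that every interval of that length contains a monochromatic
arithmetic progression with $MM'+1$ terms. Keeping every $M'$th term gives a
monochromatic progression $t_h = t_0 + hd$, $0 \leq h \leq M$, with $d \geq M'$.

Take the interval so far out that each $g_i(t) - t/\log \alpha_i$ varies by less than
$1/4$ on it. Then the integer $m_i(t_{h+1}) - m_i(t_h)$ differs from
$d / \log \alpha_i$ by less than $1/2$, so it does not depend on $h$. If $M'$ is big
enough, we have an $M$-progression.

A sub-progression of an $M$-progression has the same ratios $d_i/d_j$. So van der
Waerden's theorem also shows that if a union of two sets is large, then one of them
is. The sets that are not large therefore form a proper ideal, and we take any
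ultrafilter containing their complements.
\end{proof}

We fix $\cU$, and say that a statement holds for {\it almost all} $t$ if it holds on
a member of $\cU$. Large sets are infinite, so $\cU$ contains the cofinite sets.

A complex linear recurrence sequence $W$ agrees, for large $m$, with a unique
exponential polynomial $\sum_\xi P_\xi(m) \xi^m$. The numbers $\xi \not= 0$ with
$P_\xi \not= 0$ are its {\it roots}. We split this sum as $W' + W''$, where $W'$
collects the terms in which $\xi$ is a root of unity. The next lemma is the only
place where independence is used.

\begin{lemma}
Let $W_i$, $i \in I$, be linear recurrence sequences with
$\sum_{i \in I} W_i(m_i(t)) = 0$ for almost all $t$. Then for each block $I_b$ we have
$\sum_{i \in I_b} W''_i(m_i(t)) = 0$ for almost all $t$.
\label{separate}
\end{lemma}

\begin{proof}
We may replace each $W_i$ by its exponential polynomial. If the claim fails for
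$I_b$, then the set of $t$ for which the first sum is zero and the second is not
belongs to $\cU$. Take an $M$-progression in this set, with $M$ big. The exponential
polynomial
$$ h \mapsto \sum_{i \in I} W_i(m_i(t_0) + h d_i) $$
satisfies a recurrence whose order is bounded independently of $M$. It vanishes for
$0 \leq h \leq M$, and so it vanishes identically.

The roots of the $i$'th summand are among the $\xi^{d_i}$, where $\xi$ is a root of
$W_i$. Let $i \in I_b$ and let $\xi$ be a root of $W''_i$. Then $\xi^{d_i}$ is not a
root of unity. Suppose that $\xi^{d_i} = \zeta^{d_j}$, where $\zeta$ is a root of
$W_j$ and $j \notin I_b$. The group
$\lbrace (n,n') \in \Zee^2 : \xi^n = \zeta^{n'} \rbrace$ has rank at most $1$, because
$\xi$ is not a root of unity. Thus $d_i/d_j$ is determined by $\xi$ and $\zeta$, and
lies in a finite set of rationals that does not depend on $M$. For big $M$ this is
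impossible, since $\log \alpha_j / \log \alpha_i$ is irrational.

Hence $h \mapsto \sum_{i \in I_b} W''_i(m_i(t_0) + h d_i)$ has no root in common with
the remaining terms, and must itself vanish identically. Taking $h = 0$ gives a
contradiction.
\end{proof}

Now consider the additive group generated by all the sequences
$\gamma_{i,y}(t) = p_{i,y}(m_i(t))$. By (S1) it is finitely generated. Its elements
that vanish for almost all $t$ form a finitely generated subgroup, so they all vanish
on a single set $E \in \cU$. From now on $t$ ranges over $E$, and $\Gamma$ denotes
the group generated by the restrictions of the $\gamma_{i,y}$ to $E$. Thus $\Gamma$
is free abelian of finite rank, and
\begin{equation}
\text{if $\gamma \in \Gamma$ is nonzero, then $\gamma(t) \not= 0$ for almost all $t$.}
\label{generic}
\end{equation}

By (S1) and (\ref{scale}), each $\gamma \in \Gamma$ is $O(e^t)$. So we can define real
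numbers
$$ \lambda(\gamma) = \lim_{\cU} e^{-t} \gamma(t), \qquad
\nu(\gamma) = \inf_{t \in E} e^{-t} \gamma(t) .$$
The map $\lambda$ is a homomorphism, $\nu \leq \lambda$, and
$\nu(\gamma + \gamma') \geq \nu(\gamma) + \nu(\gamma')$. By (S2) and (\ref{scale}),
\begin{equation}
\text{for each $J$, only finitely many pairs $(i,y)$ have $\nu(\gamma_{i,y}) \leq J$.}
\label{proper}
\end{equation}
In particular, $\lambda$ is not identically zero.

\begin{lemma}
There is a decomposition
$\Gamma = \Gamma_0 \oplus \Delta_1 \oplus \cdots \oplus \Delta_r$ such that $\lambda$
vanishes on $\Gamma_0$, and $\gamma_{i,y} \in \Gamma_0 \oplus \Delta_b$ whenever
$i \in I_b$.
\label{split}
\end{lemma}

\begin{proof}
Let $\Gamma_0$ consist of the elements of $\Gamma$ that agree, for almost all $t$,
with a sum $\sum_{i \in I} V_i(m_i(t))$, where the $V_i$ are complex exponential
polynomials having only roots of unity as roots. Such sums grow at most polynomially
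in $t$, so $\lambda$ vanishes on $\Gamma_0$. Since the $V_i$ may be divided by any
nonzero integer, $\Gamma/\Gamma_0$ is torsion-free.

For $1 \leq b \leq r$, let $\Gamma_b$ be generated by the $\gamma_{i,y}$ with
$i \in I_b$. Suppose that $\gamma_b \in \Gamma_b$ and
$\gamma_1 + \cdots + \gamma_r \in \Gamma_0$. Write
$\gamma_b(t) = \sum_{i \in I_b} W_i(m_i(t))$, where the $W_i$ are linear recurrence
sequences. Then $\sum_{i \in I} (W_i - V_i)(m_i(t)) = 0$ for almost all $t$, with
$V_i$ as above. As $(W_i - V_i)'' = W''_i$, Lemma~\ref{separate} gives
$\gamma_b(t) = \sum_{i \in I_b} W'_i(m_i(t))$ for almost all $t$. So each $\gamma_b$
lies in $\Gamma_0$.

Thus $\Gamma/\Gamma_0$ is the direct sum of the images of
$\Gamma_1, \ldots, \Gamma_r$, and these images are free. We let $\Delta_b$ be
generated by a lift of a basis of the $b$'th image.
\end{proof}

\section{Generalized power series}
\label{generalized}

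Let $\cR$ be the set of formal sums $H = \sum_{\gamma \in \Gamma} h_\gamma X^\gamma$,
with $h_\gamma \in K$, such that for each $J$ only finitely many $\gamma$ in the
support of $H$ have $\nu(\gamma) \leq J$. Since $\nu$ is superadditive and bounded
below on each support, $\cR$ is a ring under the rule
$X^\gamma X^{\gamma'} = X^{\gamma + \gamma'}$. The finite sums form the subring
$K[\Gamma]$, which is a ring of Laurent polynomials and hence an integral domain.
For each $t \in E$, the map
$$ H \mapsto H|_t = \sum_\gamma h_\gamma\, x^{\gamma(t)} $$
is a ring homomorphism from $\cR$ to $K((x))$.

Let $\ord H$ be the least value of $\lambda$ on the support of $H$, with
$\ord 0 = \infty$. For $H \not= 0$ this value is attained, and only finitely often,
because $\nu \leq \lambda$. The terms attaining it form a nonzero element of
$K[\Gamma]$, and it follows that $\ord (HH') = \ord H + \ord H'$.

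Let $\cR_b$ be the subring of series supported in $\Gamma_0 \oplus \Delta_b$.

\begin{lemma}
For each $b$, let $H_{b,1}, \ldots, H_{b,s_b} \in \cR_b$ be linearly independent over
$K[\Gamma_0 \oplus \Delta_b]$. Then the products $H_{1,j_1} \cdots H_{r,j_r}$ are
linearly independent over $K[\Gamma]$.
\label{products}
\end{lemma}

\begin{proof}
Let $K_0$ be the fraction field of $K[\Gamma_0]$. Since $\lambda$ is constant on
cosets of $\Gamma_0$, a series in $\cR$ has finitely many terms in each coset. So we
can regard it as a function $\Delta_1 \times \cdots \times \Delta_r \rightarrow K_0$,
and we can regard a series in $\cR_b$ as a function $\Delta_b \rightarrow K_0$. A
product of one series from each $\cR_b$ is then the product of $r$ functions of
separate variables.

By hypothesis, for each $b$ the functions $X^{\delta} H_{b,j}$, with
$\delta \in \Delta_b$ and $1 \leq j \leq s_b$, are linearly independent over $K_0$.
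Products of linearly independent families of functions of separate variables are
linearly independent. So the series
$X^{\delta_1 + \cdots + \delta_r} H_{1,j_1} \cdots H_{r,j_r}$ are linearly independent
over $K_0$, which proves the claim.
\end{proof}

We now come to the key lemma.

\begin{lemma}
Let $H_1, \ldots, H_s \in \cR$. Suppose that for almost all $t$ the series
$H_1|_t, \ldots, H_s|_t$ satisfy a nontrivial linear relation over $K(x)$ whose
coefficients have degree $O(e^t)$. Then $H_1, \ldots, H_s$ are linearly dependent
over $K[\Gamma]$.
\label{key}
\end{lemma}

\begin{proof}
Write ${\bf H} = (H_1, \ldots, H_s) = \sum_\sigma h_\sigma X^\sigma$, with
$h_\sigma \in K^s$. We clear denominators and divide by a power of $x$. This gives a
constant $c_0 > 0$ and, for almost all $t$, a vector
$C_t = \sum_{n \in \Zee} C_t[n] x^n \in K[x]^s$ such that
\begin{equation}
C_t \cdot {\bf H}|_t = 0, \qquad C_t[0] \not= 0, \qquad
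C_t[n] = 0 \text{ unless } 0 \leq n \leq c_0 e^t .
\label{rel}
\end{equation}

Choose a basis $\epsilon_1, \ldots, \epsilon_D$ of $\Gamma$ with
$\theta = \lambda(\epsilon_1) > 0$, and put $c = c_0 + \theta + 1$. Let
${\mathcal P}_J$ be the set of nonzero vectors $P \in K[\Gamma]^s$ that are supported
in the strip $|\lambda| \leq c$ and satisfy $\ord (P \cdot {\bf H}) > J$. We first
show that ${\mathcal P}_J$ is nonempty for every $J$, and then we pass from these
approximate relations to an exact one.

\bigskip

\noindent {\it Step 1: approximate relations.} Fix $J$. For
$\gamma = \sum n_j \epsilon_j$ put $\| \gamma \| = \max_{j \geq 2} |n_j|$, with
$\| \gamma \| = 0$ if $D = 1$. For $R \in \Enn$ define the finite sets
\begin{eqnarray*}
Z &=& \lbrace 0 \rbrace \cup
\lbrace \sigma \ : \ h_\sigma \not= 0, \ \nu(\sigma) \leq J + c \rbrace, \\
A_R &=& \lbrace \gamma \ : \ \| \gamma \| \leq R, \
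0 \leq \lambda(\gamma) < \theta \rbrace, \\
B_R &=& \lbrace \gamma \ : \ \| \gamma \| \leq R, \ |\lambda(\gamma)| \leq c \rbrace,
\end{eqnarray*}
and let $\rho = \max_{\sigma \in Z} \| \sigma \|$. Note that $A_R \subseteq B_R$.
Counting along lines parallel to $\epsilon_1$ gives $|A_R| = (2R+1)^{D-1}$ and
$$ |B_{R+2\rho} \setminus B_R| \leq (2c/\theta + 1)
\left( (2R+4\rho+1)^{D-1} - (2R+1)^{D-1} \right) .$$
So we can fix $R$ such that
\begin{equation}
s\, |B_{R+2\rho} \setminus B_R| < |A_R| .
\label{folner}
\end{equation}

The set $\Omega = B_R + Z - Z - B_R$ of sums and differences is finite. By
(\ref{generic}) and the definition of $\lambda$, we can now fix $t$ such that
(\ref{rel}) holds, $\gamma(t) \not= 0$ for all nonzero $\gamma \in \Omega$, and
\begin{equation}
|e^{-t} \gamma(t) - \lambda(\gamma)| < 1 \quad \text{for all $\gamma \in \Omega$}.
\label{close}
\end{equation}

Given scalars $\kappa_\beta \in K$ for $\beta \in A_R$, define
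$G : \Gamma \rightarrow K^s$ by
$$ G(\gamma) = \sum_{\beta \in A_R} \kappa_\beta\, C_t[\gamma(t) - \beta(t)] .$$
Taking the coefficient of $x^{\eta(t) - \beta(t)}$ in $C_t \cdot {\bf H}|_t = 0$ and
summing over $\beta$ with weights $\kappa_\beta$, we get
\begin{equation}
\sum_{\sigma \in \Gamma} G(\eta - \sigma) \cdot h_\sigma = 0
\quad \text{for all $\eta \in \Gamma$},
\label{conv}
\end{equation}
where only finitely many terms are nonzero. By (\ref{folner}) we can choose the
$\kappa_\beta$, not all zero, so that $G$ vanishes on $B_{R+2\rho} \setminus B_R$.
We claim that
$$ P = \sum_{\gamma \in B_R} G(\gamma) X^\gamma $$
belongs to ${\mathcal P}_J$.

The integers $\beta(t)$, for $\beta \in A_R$, are distinct. If $\beta(t)$ is least
subject to $\kappa_\beta \not= 0$, then $G(\beta) = \kappa_\beta C_t[0] \not= 0$. So
$P \not= 0$.

Now let $\lambda(\eta) \leq J$. The coefficient of $X^\eta$ in $P \cdot {\bf H}$ is
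the part of the sum (\ref{conv}) in which $\eta - \sigma \in B_R$, and we must show
that it is zero. We may assume that $\eta - \sigma_0 \in B_R$ for some $\sigma_0$ with
$h_{\sigma_0} \not= 0$. Then $\nu(\sigma_0) \leq \lambda(\sigma_0) \leq J + c$, and so
$\eta \in B_R + Z$.

Consider any $\sigma$ with $h_\sigma \not= 0$ and $G(\eta - \sigma) \not= 0$. By
(\ref{rel}) there is $\beta \in A_R$ with
\begin{equation}
0 \leq (\eta - \sigma - \beta)(t) \leq c_0 e^t .
\label{window}
\end{equation}
Since $\eta - \beta \in \Omega$, the left inequality and (\ref{close}) give
$$ \nu(\sigma) \leq e^{-t} \sigma(t) \leq e^{-t} (\eta - \beta)(t)
< \lambda(\eta - \beta) + 1 \leq J + c .$$
So $\sigma \in Z$. It follows that $\| \eta - \sigma \| \leq R + 2\rho$ and
$\eta - \sigma - \beta \in \Omega$. Now (\ref{close}) and (\ref{window}) give
$-1 < \lambda(\eta - \sigma - \beta) < c_0 + 1$, whence
$|\lambda(\eta - \sigma)| \leq c$. Thus $\eta - \sigma \in B_{R+2\rho}$, and by the
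choice of the $\kappa_\beta$ we have $\eta - \sigma \in B_R$.

The coefficient of $X^\eta$ is therefore the whole sum (\ref{conv}), which is zero.
This proves the claim.

\bigskip

\noindent {\it Step 2: an exact relation.} Let $V_J$ be the span of ${\mathcal P}_J$
over the fraction field of $K[\Gamma]$. These spaces have dimension at most $s$ and
shrink as $J$ grows, so they are all equal for $J \geq J_0$, say. Fix
$P \in {\mathcal P}_{J_0}$.

Given $J \geq J_0$, choose a basis $P_1, \ldots, P_d$ of $V_J$ inside
${\mathcal P}_J$. By Cramer's rule,
$$ Q P = Q_1 P_1 + \cdots + Q_d P_d ,$$
where $Q \not= 0$ and the $Q_j$ are $d \times d$ determinants formed from entries of
$P, P_1, \ldots, P_d$. These determinants are supported in $|\lambda| \leq sc$. Taking
the scalar product with $\bf H$, we get
$$ sc + \ord (P \cdot {\bf H}) \geq \ord \bigl( Q\, (P \cdot {\bf H}) \bigr)
> J - sc .$$
Neither $P$ nor $c$ depends on $J$, and so $P \cdot {\bf H} = 0$.
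\end{proof}

\begin{remark}
The comparison of interior and boundary in Step 1 is borrowed from the Garden of
Eden theorem for linear cellular automata \cite{CC}.
\end{remark}

\section{Linear disjointness}
\label{proofsec}

We can now put the pieces together.

\begin{proof}[Proof of Theorem~\ref{main}]
Consider the series $G \in K((x))$ for which there exist $H_1, \ldots, H_s \in \cR_b$
such that, for almost all $t$,
\begin{equation}
G = \sum_{1 \leq j \leq s} A_{j,t}\, H_j|_t
\quad \text{with $A_{j,t} \in K(x)$ of degree $O(e^t)$}.
\label{expand}
\end{equation}
These series form a $K(x)$-algebra. It contains $F_i$ for each $i \in I_b$: we use
(S3) at level $m_i(t)$ together with (\ref{scale}), and take
$H_j = \sum_y w_{j,y} X^{\gamma_{i,y}}$, which lies in $\cR_b$ by (\ref{proper}) and
Lemma~\ref{split}. So every $G \in \cA_b$ has an expansion (\ref{expand}).

Let
$$ \omega = \sum_n G_{n,1} \otimes \cdots \otimes G_{n,r}, \qquad G_{n,b} \in \cA_b, $$
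be a finite sum in the kernel of the multiplication map. For each $b$, expand all the
$G_{n,b}$ as in (\ref{expand}). Among the finitely many elements of $\cR_b$ that
occur, choose a maximal family $H_{b,1}, \ldots, H_{b,s_b}$ that is linearly
independent over $K[\Gamma_0 \oplus \Delta_b]$.

Any other element $H$ that occurs satisfies $QH = \sum_j Q_j H_{b,j}$, with
$Q, Q_j \in K[\Gamma]$ and $Q \not= 0$. By (\ref{generic}) we have $Q|_t \not= 0$ for
almost all $t$, and the quotients $Q_j|_t / Q|_t$ have degree $O(e^t)$. So for almost
all $t$ we can write
$$ G_{n,b} = \sum_{1 \leq j \leq s_b} A_{n,b,j,t}\, H_{b,j}|_t ,$$
with coefficients of degree $O(e^t)$.

Since $K(x)$ is a field, $\cA_1 \otimes \cdots \otimes \cA_r$ embeds in the $r$'th
tensor power of $K((x))$. There we have, for almost all $t$,
\begin{equation}
\omega = \sum_{{\bf j} = (j_1, \ldots, j_r)} C_{{\bf j},t}\
H_{1,j_1}|_t \otimes \cdots \otimes H_{r,j_r}|_t ,
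\label{omega}
\end{equation}
where $C_{{\bf j},t} = \sum_n \prod_b A_{n,b,j_b,t}$ has degree $O(e^t)$. Applying the
multiplication map gives
$$ \sum_{\bf j} C_{{\bf j},t}\, (H_{1,j_1} \cdots H_{r,j_r})|_t = 0 .$$
If $\omega \not= 0$, then by (\ref{omega}) this relation is nontrivial for almost all
$t$. By Lemma~\ref{key} the products $H_{1,j_1} \cdots H_{r,j_r}$ are then linearly
dependent over $K[\Gamma]$, contrary to Lemma~\ref{products}. Hence $\omega = 0$.
\end{proof}

\section{Applications to regular sequences and morphic words}
\label{cobham}

We will need a weighted version of the counting principle of \cite{CRS}. A subset of
$\Enn^d$ is {\it $S$-recognizable} if the representations of its tuples, padded on
the left to the length of the longest with a new symbol, form a regular language.

\begin{lemma}
Let $X \subseteq \Enn^3$ be $S$-recognizable, with $i,j \leq n$ for all
$(i,j,n) \in X$. If $f$ and $g$ are $(K,S)$-regular, then so is
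$n \mapsto \sum_{(i,j,n) \in X} f(i) g(j)$, and the construction is effective.
\label{count}
\end{lemma}

\begin{proof}
Let $\mu$ and $\mu'$ come from linear representations of $f$ and $g$, and let both
send the padding symbol to the identity. Let $\mu''$ give the transition matrices of
a deterministic automaton for $X$. Assign to a letter $c$ the sum of Kronecker
products $\sum_{a,b} \mu(a) \otimes \mu'(b) \otimes \mu''([a,b,c])$, and use the
Kronecker products of the initial vectors and of the final vectors.
\end{proof}

Call a sequence {\it ultimately quasi-polynomial} if its generating series has the
form $P(x)/(1-x^h)^d$ with $P \in K[x]$ and $h \geq 1$. In characteristic $0$ this
means that, for large $n$, the sequence is given by a polynomial on each residue
class modulo some $h$. Our first application is Cobham's theorem for regular
sequences in arbitrary systems.

\begin{theorem}
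Let $S$ and $T$ be independent systems, and let $f : \Enn \rightarrow K$. The
following are equivalent.
\begin{itemize}
\item[(a)] $f$ is both $(K,S)$-regular and $(K,T)$-regular.
\item[(b)] $f$ is $(K,S)$-regular and its generating series $F$ is rational.
\item[(c)] $f$ is ultimately quasi-polynomial.
\item[(d)] $f$ is regular in every system.
\end{itemize}
\label{regcob}
\end{theorem}

\begin{proof}
(a) $\implies$ (b): Apply Corollary~\ref{meet}.

\bigskip

\noindent (b) $\implies$ (c): Write $F = P/Q$ in lowest terms, and suppose that
$Q(1/\xi) = 0$, where $\xi$ is not a root of unity. Let $K'$ be a finitely generated
field containing $\xi$, the coefficients of $P$ and $Q$, and the entries of a linear
representation of $f$. There is an absolute value on $K'$ with $|\xi| > 1$. Indeed,
the field generated by $\xi$ has one, given by the degree if $\xi$ is transcendental
over the prime field and by Kronecker's theorem otherwise, and absolute values extend
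to finitely generated extensions.

By Lemma~\ref{growth} the word $(n)_S$ has length $O(\log n)$, so $|f(n)|$ grows at
most polynomially. Thus $F$ converges at $1/\xi$ in the completion of $K'$, and
$QF = P$ gives $P(1/\xi) = 0$, a contradiction. So $Q$ divides some $(1-x^h)^d$.

\bigskip

\noindent (c) $\implies$ (d): Finitely supported sequences are regular. In every
system the order relation is recognizable, and so are the residue classes \cite{LR}.
Apply Lemma~\ref{count} with $g = 1$ and
$X = \lbrace (i,0,n) : i \leq n, \ i \equiv n \ ({\rm mod}\ h) \rbrace$. It shows that
dividing the generating series by $1 - x^h$ preserves regularity.

\bigskip

\noindent (d) $\implies$ (a): Immediate.
\end{proof}

\begin{remark}
For integer bases this is due to Bell \cite{Bell}. A sequence that takes finitely
many values and has a rational generating series is ultimately periodic, so for such
sequences we get a new proof of the theorem of Durand \cite{Durand}.
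\end{remark}

We now turn to algebraic independence.

\begin{theorem}
Let $S_1, \ldots, S_r$ be pairwise independent systems. For each $i$ let $f_i$ be a
$(K,S_i)$-regular sequence that is not ultimately quasi-polynomial. Suppose that
either
\begin{itemize}
\item[(a)] $K$ is finite of characteristic $p$, and the growth rate of each $S_i$ is
independent of $p$; or
\item[(b)] $K$ has characteristic $0$.
\end{itemize}
Then the generating series of $f_1, \ldots, f_r$ are algebraically independent over
$K(x)$.
\label{algind}
\end{theorem}

\begin{proof}
By Theorem~\ref{main}, it suffices to show that each of these series $F$ is
transcendental over $K(x)$. By the implication (b) $\implies$ (c) above, $F$ is not
rational.

(a) If $F$ were algebraic, its coefficients would be $p$-automatic by Christol's
theorem \cite{CKMR}, and $F$ would be rational by Corollary~\ref{meet}.

(b) We may take $K$ algebraically closed. Suppose that $\Phi(x,F) = 0$, with
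$\Phi \in K[x,y]$ irreducible. Let $R \subseteq K$ be a finitely generated ring
containing the coefficients of $\Phi$ and the entries of a linear representation. By
the Bertini-Noether theorem (\cite{FJ}, Prop.~9.4.3), after inverting one nonzero
element of $R$ we may assume that $\Phi$ stays irreducible, with the same degree in
$y$, modulo every maximal ideal. The residue fields of these ideals are finite, and
all but finitely many primes occur as their characteristics. At most one prime is
dependent on the growth rate. So the argument for (a) shows that some reduction of
$F$ is rational. Hence $\Phi$ has degree $1$ in $y$, and $F$ is rational, a
contradiction.
\end{proof}

A {\it morphic word} over $K$ is a sequence $\tau(\varphi^\omega(a))$, where the
morphism $\varphi$ is prolongable on $a$ and $\tau$ maps letters to elements of $K$.
The {\it growth rate} of this presentation is $\lim |\varphi^m(a)|^{1/m}$.

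\begin{corollary}
Take finitely many morphic words over $K$, none ultimately periodic, whose growth
rates exceed $1$ and are pairwise independent. If $K$ has characteristic $0$, then
their generating series are algebraically independent over $K(x)$. The same holds if
$K$ is finite and its characteristic is independent of each growth rate.
\label{morphic}
\end{corollary}

\begin{proof}
We use the usual correspondence between morphic words and systems \cite{RM}. Form the
automaton whose states are the letters, and in which the digit $j$ leads from $b$ to
the letter at position $j$ of $\varphi(b)$, counting from $0$. The labels of the paths
from $a$ that do not begin with $0$ define a system $S$ with
$N(m+1) = |\varphi^m(a)|$. The state reached on $(n)_S$ is the letter at position $n$
of $\varphi^\omega(a)$, so the word is $(K,S)$-regular. Now apply
Theorem~\ref{algind}.
\end{proof}

\begin{example}
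Consider the fixed points beginning with $0$ of the three morphisms
$$ 0 \rightarrow 001,\ 1 \rightarrow 1; \qquad
0 \rightarrow 0010,\ 1 \rightarrow 1; \qquad
0 \rightarrow 0111,\ 1 \rightarrow 0 .$$
None is ultimately periodic; the second is the Chacon word. The growth rates are $2$,
$3$, and $(1+\sqrt{13})/2$. The first two morphisms are not primitive and have $1$ as
an eigenvalue, and the third is not of Pisot type. The three generating series are
algebraically independent over ${\mathbb C}(x)$, and also over $\Eff_p(x)$ for every
prime $p \geq 5$.
\end{example}

Working in characteristic $2$ gives a form of Cobham's theorem for several sets at
once.

\begin{corollary}
Let $X \subseteq \Enn$ be $S$-recognizable, and let each of
$X_1, \ldots, X_r \subseteq \Enn$ be recognizable in some system independent of $S$.
Then $X$ is ultimately periodic if either
\begin{itemize}
\item[(a)] $X$ is the symmetric difference of $X_1, \ldots, X_r$; or
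\item[(b)] $X = X_1 + \cdots + X_r$, and each element of $X$ has exactly one
representation as such a sum.
\end{itemize}
\label{sets}
\end{corollary}

\begin{proof}
Over $\Eff_2$, the series $\sum_{n \in X} x^n$ is the sum, or the product, of the
corresponding series for the $X_i$. By Corollary~\ref{meet} it is rational.
\end{proof}

\section{Applications to enumeration}
\label{enum}

We return to the questions of the introduction. Let $U$ be a Pisot numeration system,
such as an integer base. The method of \cite{CRS} shows that many quantities attached
to a $U$-automatic word are $(\Enni,U)$-regular, that is, they have linear
representations over the semiring $\Enni$. Among them are the numbers of factors,
palindromes, and unbordered factors of length $n$, and the recurrence function. Apart
from degenerate cases, each such quantity determines the growth rate of $U$ up to a
rational power.

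\begin{theorem}
Let $f : \Enn \rightarrow \Enni$ have linear representations over $\Enni$ in two
independent systems. Then $\lbrace n : f(n) = \infty \rbrace$ is ultimately periodic,
and replacing these infinite values by $0$ makes $f$ ultimately quasi-polynomial.
\end{theorem}

\begin{proof}
It is shown in \cite{CRS} that the words on which an $\Enni$-recognizable series is
infinite form a regular language, and that replacing the infinite values by $0$ gives
an $\Enn$-recognizable series. Apply Theorem~\ref{regcob}, with $K = \Que$, to the
characteristic sequence of the set and to the modified sequence.
\end{proof}

The logical method cannot be applied to two independent bases at once, because the
resulting first-order theory is undecidable \cite{Villemaire}. Nevertheless,
identities built from counting functions by sums, shifts, and convolutions can be
checked mechanically, even when they mix several systems.

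\begin{theorem}
Fix pairwise independent Pisot numeration systems $U_1, \ldots, U_r$. There is an
algorithm that, given linear representations over $\Que$ of sequences
$f_1, \ldots, f_s$, each in one of these systems, and a polynomial
$\Phi \in \Que(x)[y_1, \ldots, y_s]$, decides whether the generating series satisfy
$\Phi(F_1, \ldots, F_s) = 0$.
\label{decide}
\end{theorem}

\begin{proof}
In a Pisot system the relation $i + j = n$ is recognizable \cite{FS,BH}. So by
Lemma~\ref{count}, the generating series of $(\Que,U_b)$-regular sequences form a
$\Que[x]$-algebra in which we can compute. We can also test its elements for equality
with zero \cite{BR}. Hence, after clearing denominators, we can test any relation that
involves a single system.

We can therefore enumerate the ideal generated by all such relations. By
Theorem~\ref{main}, $\Phi(F_1, \ldots, F_s) = 0$ if and only if $\Phi$ belongs to this
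ideal. We run the enumeration in parallel with a search for a nonzero coefficient of
$\Phi(F_1, \ldots, F_s)$. Exactly one of the two searches succeeds.
\end{proof}

\section{Closing remarks}

Theorem~\ref{main} also covers relations that involve derivatives, or substitutions
$x \rightarrow x^j$. Indeed, if $f$ is $(K,S)$-regular, then so is $n f(n)$, by
Theorem~\ref{regcob} and Lemma~\ref{count}; and if $F(x)$ is $\alpha$-self-similar,
then so is $F(x^j)$.

Our proof gives no bound on the running time in Theorem~\ref{decide}. It also says
nothing about the values of the series at algebraic points, which for Mahler series
are treated in \cite{AF}. We close with two further questions that it leaves open.

\begin{openproblem}
Is there an analogue of Theorem~\ref{main} for termwise products? In particular, does
Corollary~\ref{sets} (a) hold for arbitrary Boolean combinations?
\end{openproblem}

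\begin{openproblem}
Does Theorem~\ref{main} remain true if we add one more block, coming from abstract
numeration systems of polynomial growth?
\end{openproblem}

\end{document}
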